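\documentclass{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{{\rm X}}
\newcommand{\Y}{{\rm Y}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\e}{{\sf e}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Leb}{\mathcal L^n}
\newcommand{\DD}{\mathbf D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cd}{\mathrm{CD}}
\newcommand{\mcp}{\mathrm{MCP}}
\newcommand{\fr}{\hfill$\blacksquare$}
\renewcommand{\d}{{\rm d}}
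\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}

\title[Rectifiability of CD spaces with almost unique tangents]{Rectifiability of $\cd(K,N)$ spaces with almost unique tangent cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a $\cd(K,N)$ space is rectifiable if and only if its tangent cones are almost everywhere unique. Nothing is assumed on the densities of the measure, on the tangent norms or on the branching of geodesics.

In fact there is a gap: the space is rectifiable wherever the set of its tangent cones has diameter smaller than a constant depending only on $N$. This follows from an $\eps$-regularity theorem for $\mcp(K,N)$ spaces, whose proof is of first order.
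\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Spaces satisfying the curvature-dimension condition $\cd(K,N)$ of Lott--Villani \cite{LV} and Sturm \cite{St}, or the weaker measure contraction property $\mcp(K,N)$ \cite{Oh}, carry a rich first-order calculus. For instance, Gigli and Nobili \cite{GN} showed that density bounds along Wasserstein geodesics, available on non branching $\mcp(K,N)$ spaces, make weak gradients and the cotangent module independent of the Sobolev exponent $p$.

One would like to know that this calculus is the classical one, read in bi-Lipschitz charts. This is the problem of rectifiability, one of the main open questions on $\cd(K,N)$ spaces. The results closest to ours are the following:
\begin{itemize}
\item[-] Infinitesimally Hilbertian $\cd(K,N)$ spaces are covered by bi-Lipschitz charts (Mondino--Naber \cite{MN}). The proof relies on the splitting theorem, which fails for general norms.
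\item[-] $\mcp(K,N)$ spaces with finite upper $N$-density are rectifiable (Li \cite{Li}). The Heisenberg group is an unrectifiable $\mcp(0,5)$ space \cite{Ju}.
\item[-] Magnabosco--Mondino--Rossi \cite{MMR} (for $n<5$) and Magnabosco--Rossi \cite{MR} (for all $n$) proved that a $\cd(K,N)$ space with a.e.\ unique tangent cones is rectifiable, provided that for some $n>0$
\begin{equation}\label{eq:ahl}
0<\varliminf_{r\downarrow0}\frac{\mm(B_r(x))}{r^n}\le\varlimsup_{r\downarrow0}\frac{\mm(B_r(x))}{r^n}<\infty\qquad\mm\text{-a.e. }x.
\end{equation}
\end{itemize}
In \cite{MMR,MR} curvature is used to identify the tangent cones. Rectifiability then follows from Bate's criterion \cite{Ba}, which needs density bounds. Such bounds cannot be read on tangent cones: a space may look flatter and flatter at small scales while the errors committed at each scale add up to an infinite distortion.

In this paper we show that curvature bounds forbid this accumulation. Our results are:
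\begin{itemize}
\item[a)] There is $\delta(N)>0$ such that, in any $\mcp(K,N)$ space, the set of points $x$ at which all tangent cones are $\delta(N)$-close to one normed space $V_x$ is rectifiable (Theorem \ref{thm:mcp}).
\item[b)] There is $\delta'(N)>0$ such that, in any $\cd(K,N)$ space, the set of points at which any two tangent cones are $\delta'(N)$-close to each other is rectifiable (Theorem \ref{thm:cd}).
\item[c)] In particular, a $\cd(K,N)$ space is rectifiable if and only if its tangent cones are a.e.\ unique. The bounds \eqref{eq:ahl}, with an integer $n=n(x)$, become a conclusion (Corollary \ref{cor}).
\end{itemize}
We do not prove that every $\cd(K,N)$ space is rectifiable. By b), that problem is reduced to excluding oscillations of a definite size among the blow-ups at a typical point.

The mechanism is a macroscopic form of independence on $p$. We follow a chart down the scales until its distortion reaches a small threshold $\eta$. If the space is unrectifiable this happens almost everywhere, and at the stopping scale we see a rapidly oscillating Finsler metric on a cube. By the measure contraction property, its $L^1$ and $L^\infty$ energies have the same homogenized limit. We prove that this forces its volume to exceed the flat one by at most $o(\eta^2)$ (Proposition \ref{prop:vol}). On the other hand, the chart can be chosen so that distortion $\eta$ costs an excess of volume $c\eta^2$ (Lemma \ref{lem:null}).

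Several tools are borrowed. Second-order expansions in Fourier variables are those of small amplitude homogenization \cite{Ta}. Bounding Finsler volumes from below by minors of $1$-Lipschitz functions is an idea of Burago--Ivanov \cite{BI}. The stopping time is of David--Semmes type \cite{DS}. The passage from contractions to a point to contractions to a finite set is as in \cite{CH}, and the use of plans with small compression to get lower semicontinuity of energies is as in \cite{GMS}.

\section{Preliminaries}

\begin{quote}
\begin{center}\textbf{Standing notation}\end{center}
\noindent $V=(\R^n,F)$, $n\ge1$, is a normed space, $B^V_r$ is its ball of radius $r$, $H$ is the dual norm and $B^*:=\{H\le1\}$. No smoothness or strict convexity is assumed. Coordinates are chosen so that the linear isometries of $V$ are orthogonal. Those of determinant $1$ form a compact group $G\subset SO(n)$, which preserves both $F$ and $H$. Matrices carry the Frobenius norm. We fix $N\in(1,\infty)$.
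\end{quote}

\subsection{Averages on normed spaces}
We write $\langle\cdot\rangle_H$ for the integral with respect to the probability measure proportional to $e^{-H(p)}\d p$, and similarly $\langle\cdot\rangle_F$. The notation also applies to the distributional Hessian $D^2H$, which is a nonnegative matrix-valued measure. For a Lipschitz vector field $Y$,
\begin{equation}\label{eq:ibp}
\langle\nabla H\cdot Y\rangle_H=\langle\dive Y\rangle_H .
\end{equation}
If $Y$ is smooth and $\|Y\|:=|Y(0)|+\Lip(Y)$ is small, then
\begin{equation}\label{eq:taylor}
\big\langle H(p+Y(p))-H(p)\big\rangle_H=\big\langle\nabla H\cdot Y+\tfrac12D^2H(Y,Y)\big\rangle_H+O(\|Y\|^3).
\end{equation}
To see this, mollify $H$, write Taylor's formula with integral remainder and substitute $q=p+tY(p)$ in the remainder. This changes $Y$ by $O(\|Y\|^2(1+|p|))$, the Jacobian by $O(\|Y\|)$ and the logarithm of the weight by $O(\|Y\|(1+|p|))$. The mass of $D^2H$ on balls grows polynomially, uniformly in the mollification, and \eqref{eq:taylor} follows.

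\subsection{Tangent cones and curvature bounds}
A metric measure space $(\X,\sfd,\mm)$ is complete, separable and not a single point, and $\mm$ is boundedly finite with full support. We write $\lip$ for the local Lipschitz constant and $\e_t(\gamma):=\gamma_t$.

We use $\mcp(K,N)$ in the sense of Ohta \cite{Oh}. Such a space is proper, geodesic and uniformly locally doubling. For $o\in\X$ and $E\subset B_D(o)$ Borel, there is a measure $\pi$ on geodesics ending at $o$ with
\begin{equation}\label{eq:mcp}
(\e_0)_\sharp\pi=\mm|_E,\qquad(\e_t)_\sharp\pi\le(1-t)^{-N}e^{Dt\sqrt{(N-1)K^-}}\,\mm\quad\forall t\in[0,1).
\end{equation}
The condition $\cd(K,N)$ of \cite{St} implies $\mcp(K,N)$ \cite{Ra} and is stable under pointed measured Gromov--Hausdorff (pmGH) convergence. Converging spaces will be regarded as subsets of a common proper space.

$\Tan(\X,x)$ is the set of pointed Gromov--Hausdorff limits of $(\X,\sfd/r,x)$ as $r\downarrow0$. For pointed proper geodesic spaces, $\DD(\Y,\Y')$ is the pointed Gromov--Hausdorff distance between the closed unit balls around the base points. It is continuous under pointed convergence. Diameters of sets of spaces refer to $\DD$.

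\begin{definition}[Rectifiability]
A set $E\subset\X$ is \emph{rectifiable} if it is covered, up to an $\mm$-negligible set, by countably many compact sets $E_i$, where $E_i$ is bi-Lipschitz to a subset of $\R^{n_i}$ and $\mm|_{E_i}\ll\mathcal H^{n_i}$.
\end{definition}

The next three results are needed only in Section \ref{sec:cd}.

\begin{theorem}\label{thm:known}\ 
\begin{itemize}
\item[{\rm i)}] {\rm\cite[Theorem 1.1]{LD1}} If $\mm$ is locally doubling, then for $\mm$-a.e.\ $x$ the set $\Tan(\X,x)$ is closed under change of base point.
\item[{\rm ii)}] {\rm\cite{LD2}} A locally compact, geodesic, isometrically homogeneous space which is isometric to a nontrivial rescaling of itself is a sub-Finsler Carnot group.
\item[{\rm iii)}] {\rm\cite[Theorem 1.1]{MR}} A sub-Finsler Carnot group which is $\cd(K,N)$ for a Haar measure is abelian, hence a normed space.
\end{itemize}
\end{theorem}

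\section{Translations on almost flat spaces}

The following lemma is the only place where we use more of $\mcp(K,N)$ than the geodesic and doubling properties. It lifts translations to test plans whose compression tends to $1$. Normed spaces are the Carnot groups of step one.

\begin{lemma}\label{lem:plans}
Let $(\X_j,\sfd_j,\mm_j,x_j)$ be $\mcp(K_j,N)$ spaces with $K_j\to0$, converging in the pmGH sense to $(\mathbb G,\sfd,\nu,e)$, where $\mathbb G$ is a sub-Finsler Carnot group. Let $v$ be an exposed point of the unit ball of the first layer, and $R>0$. Then there are finite measures $\pi_j$ on $C([0,1],\X_j)$ such that, as $j\to\infty$:
\begin{itemize}
\item[{\rm i)}] $(\e_0)_\sharp\pi_j=\mm_j|_{B_R(x_j)}$ and $(\e_t)_\sharp\pi_j\le(1+o(1))\mm_j$ for every $t\in[0,1]$;
\item[{\rm ii)}] $\pi_j$ is concentrated on $(1+o(1))$-Lipschitz curves, each uniformly $o(1)$-close to a curve $t\mapsto y\exp(tv)$, $y\in\mathbb G$.
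\end{itemize}
Moreover, $\nu$ is a Haar measure.
\end{lemma}

\begin{proof}
Let $\xi$ be a linear functional exposing $v$, with $\xi(v)=1$, and let $\ell:\mathbb G\to\R$ be its composition with the projection on the first layer. Fix $T>R+1$ and put $\Sigma:=\{\ell=T\}\cap\bar B_{4T}(e)$. Along a unit speed curve $\ell$ grows at rate at most $1$, with equality only for velocity $v$. Hence for $y\in\bar B_R(e)$ the only shortest path from $y$ to $\Sigma$ is $t\mapsto y\exp(t(T-\ell(y))v)$.

Take finite sets $O_j\subset\X_j$ converging to $\Sigma$. Choose $c_o\in[0,1/j]$, $o\in O_j$, so that for $\mm_j$-a.e.\ $x$ the function $o\mapsto\sfd_j(x,o)+c_o$ has a unique minimizer; each difference $c_o-c_{o'}$ only has to avoid a countable set. Let $C_o$ be the set where the unique minimizer is $o$. By the triangle inequality, geodesics from $C_o$ to $o$ stay in $C_o$. So we can apply \eqref{eq:mcp} to each $C_o\cap B_R(x_j)$ and add the resulting measures without worsening the density bound.

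Restrict the curves to $[0,1/T]$ and reparametrize them on $[0,1]$. For large $j$ the compression is at most $(1-1/T)^{-N}+o(1)$, the speed is at most $1+R/T+o(1)$, and by compactness the curves are $o(1)$-close to the curves $t\mapsto y\exp(t(1-\ell(y)/T)v)$. Letting $T=T_j\to\infty$ slowly gives i) and ii).

In the limit, right translation by $\exp(tv)$ sends $\nu$ to a measure $\le\nu$. The same holds for $-v$, so $\nu$ is invariant. Exposed points span the first layer, so these translations generate $\mathbb G$.
\end{proof}

We shall also lift functions.

\begin{lemma}\label{lem:lift}
Let $\X_j$ be as in Lemma \ref{lem:plans}, with limit $(V,c\Leb)$, and let $g:V\to\R$ be Lipschitz. On any ball of fixed radius there are $C(V,N)\Lip(g)$-Lipschitz functions $g_j$, converging uniformly to $g$, such that
\[
\varlimsup_{j\to\infty}\int_{D_j}\lip g_j\,\d\mm_j\le c\int_DH(\nabla g)\,\d\Leb
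\]
whenever the Borel subsets $D_j$ of the ball accumulate only on the compact set $D$.
\end{lemma}

\begin{proof}
By mollification and a diagonal argument we may assume $g\in C^1$. Take a $C/r$-Lipschitz partition of unity $(\chi_a)$ on $\X_j$, subordinate to balls of radius $r$ with bounded overlap. Let $g_a$ be the affine function tangent to $g$ at a point of $V$ closest to the center of the $a$-th ball, extended to the ambient space with the same Lipschitz constant. Then $\sum_a\chi_ag_a$ is close to $g$, and its local Lipschitz constant is at most $H(\nabla g)$ plus an error which vanishes as $j\to\infty$ and then $r\to0$.
\end{proof}

\section{A volume inequality for almost flat Finsler tori}

This section takes place in $\R^n$. We perturb the dual norm to $H(A(x)p)$, where $A=I+M$, and the Lebesgue measure by a weight $\rho=1+r$.

\subsection{Two quadratic forms}
For an $n\times n$ matrix $M$, $r\in\R$ and $Y,Z\in C_c^\infty(\R^n;\R^n)$ we put $X(p):=Mp+Y(p)$ and
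\begin{align*}
\cP(M,r,Y)&:=\big\langle\nabla H\cdot MY+\tfrac12D^2H(X,X)+r\,\nabla H\cdot X\big\rangle_H+\tfrac12\big((\tr M)^2+\tr(M^2)\big),\\
\cQ(M,Z)&:=\big\langle D^2F(Z,Z)-M\nabla F\cdot Z\big\rangle_F .
\end{align*}
These are the second variations that will come from the $L^1$ and the $L^\infty$ energy. Below, the unit vector $\kappa$ is the direction of an oscillation.

\begin{definition}
The pair $(\kappa,M)$ is \emph{balanced} if for every $v\in\kappa^\perp\setminus\{0\}$ there is $p\in\partial F(v)$ with $Mp\cdot v=0$.
\end{definition}

\begin{lemma}\label{lem:unbal}
If $(\kappa,M)$ is not balanced, then $\inf\{\cQ(M,Z):Z\in C_c^\infty(\R^n;\kappa^\perp)\}=-\infty$.
\end{lemma}

\begin{proof}
For some $v_0\in\kappa^\perp\setminus\{0\}$ the function $p\mapsto Mp\cdot v_0$ does not vanish on the compact convex set $\partial F(v_0)$. Say it is positive; otherwise change the sign of $Z$ below. Put $a:=\kappa\cdot v$. By upper semicontinuity of $\partial F$, we have $M\nabla F(v)\cdot(v-a\kappa)\ge c>0$ for a.e.\ $v$ in a ball $U$ around $v_0$.

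Let $\chi\in C_c^\infty(U;[0,1])$ equal $1$ near $v_0$, and let $\phi_\theta\le2/\theta$ be a smooth probability density supported in $(\theta,2\theta)$. For $T>0$ set
\[
Z(v):=T\phi_\theta(a)\chi(v)(v-a\kappa)\in\kappa^\perp .
\]
For small $\theta$ we have $\langle M\nabla F\cdot Z\rangle_F\ge c'T$, with $c'>0$ independent of $T$ and $\theta$. By homogeneity $D^2F\,v=0$, hence
\[
\langle D^2F(Z,Z)\rangle_F\le CT^2\,\partial_\kappa^2F\big(U\cap\{\theta<a<2\theta\}\big).
\]
This tends to $0$ with $\theta$, because $\partial^2_\kappa F$ is a finite measure on $U$. So the infimum is at most $-c'T$ for every $T$.
\end{proof}

\begin{lemma}\label{lem:bal}
For $\varphi\in C_c^\infty(\R^n)$ and $\zeta:=\nabla H\cdot(Mp+\varphi\kappa)$ it holds
\begin{equation}\label{eq:P}
\cP(M,r,\varphi\kappa)=\big\langle\tfrac12\zeta^2-\zeta\,\partial_\kappa\varphi+r\zeta\big\rangle_H .
\end{equation}
If $(\kappa,M)$ is balanced, then $\inf_\varphi\cP(M,r,\varphi\kappa)\le0$ for every $r$.
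\end{lemma}

\begin{proof}
We drop the subscript $H$.

\noindent\textsc{Step 1: the identity.} Two integrations by parts, justified by mollifying $H$, give the Bochner-type formula
\[
\langle(\dive X-\zeta)^2\rangle=\langle\tr((DX)^2)+D^2H(X,X)\rangle .
\]
Here $\dive X=\tr M+\partial_\kappa\varphi$ and $\tr((DX)^2)=\tr(M^2)+2\nabla\varphi\cdot M\kappa+(\partial_\kappa\varphi)^2$. By \eqref{eq:ibp}, $\langle\zeta\rangle=\tr M+\langle\partial_\kappa\varphi\rangle$. Therefore
\[
\langle D^2H(X,X)\rangle=\langle\zeta^2-2\zeta\,\partial_\kappa\varphi-2\nabla\varphi\cdot M\kappa\rangle-(\tr M)^2-\tr(M^2).
\]
Since $\langle\nabla H\cdot\varphi M\kappa\rangle=\langle\nabla\varphi\cdot M\kappa\rangle$, we get \eqref{eq:P}.

\noindent\textsc{Step 2: reduction to lines.} By a cut-off, the infimum of the right hand side of \eqref{eq:P} is the same over all smooth Lipschitz $\varphi$. Replacing $M$ by $M+r\kappa\otimes\kappa$ and $\varphi$ by $\varphi-r\kappa\cdot p$ preserves $\zeta$ and balancedness, and reduces us to $r=0$.

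Put $a:=\partial_\kappa H$ and $b:=\nabla H\cdot Mp$, both in $BV_{loc}$. Then $\zeta=b+a\varphi$, and integrating by parts
\[
\cP(M,0,\varphi\kappa)=\big\langle\tfrac12b^2+\varphi\,\partial_\kappa b+\tfrac12\varphi^2\,\partial_\kappa a\big\rangle .
\]
If the infimum is $-\infty$ we are done. Otherwise, by Riesz' theorem, $\partial_\kappa b=g\,\partial_\kappa a$ for some $g\in L^2(e^{-H}\partial_\kappa a)$, and the infimum equals $\frac12\langle b^2-g^2\partial_\kappa a\rangle$. By slicing \cite[Section 3.11]{AFP}, on a.e.\ line $t\mapsto p_0+t\kappa$, $p_0\in\kappa^\perp$, the map $\nabla H$ is locally $BV$ and $\d b=g\,\d a$. It suffices to prove on a.e.\ line that
\begin{equation}\label{eq:hardy}
\int b^2e^{-H}\,\d t\le\int g^2e^{-H}\,\d a .
\end{equation}
Let $t(\sigma)$, $|\sigma|<H(\kappa)$, be the generalized inverse of the nondecreasing function $a$. Then $b=\Theta(a)$ a.e., where $\Theta'(\sigma)=g(t(\sigma))$. Note that $\Theta$ is affine on the intervals over which $a$ jumps.

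\noindent\textsc{Step 3: $\Theta(0)=0$.} If $n=1$ this holds because $b\to0$ at the origin. Let $n\ge2$. The function $\bar H(p_0):=\min_tH(p_0+t\kappa)$ is the dual norm of $\bar F:=F|_{\kappa^\perp}$. We may assume that it is differentiable at $p_0$, with gradient $v$. Then $\partial H(p)\cap\kappa^\perp=\{v\}$ at each minimum point $p$ of $H$ on the line.

We claim that $Mp\cdot v=0$ at one of these points. For $w\in\kappa^\perp\setminus\{0\}$ let $S(w)$ be the orthogonal projection on $\kappa^\perp$ of $\{p\in\partial F(w):Mp\cdot w=0\}$. These sets are nonempty, convex and contained in $\partial\bar F(w)$, and they have closed graph. Since $\partial\bar F(v)$ is the convex hull of limits of gradients, $S(v)=\partial\bar F(v)$. This set contains $p_0/\bar H(p_0)$, which gives the claim.

If the minimum points form a nontrivial segment, then $\nabla H=v$ a.e.\ on it. Thus $Mp\cdot v=\Theta(0)$ on the whole segment. If there is a single minimum point $p$, the one-sided limits of $\nabla H$ at $p$ lie in $\partial H(p)$. A convex combination of them lies in $\kappa^\perp$, hence equals $v$, and the same combination of the one-sided limits of $b$ gives $\Theta(0)=Mp\cdot v$. In both cases $\Theta(0)=0$.

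\noindent\textsc{Step 4: a Hardy inequality.} Where $a>0$, Cauchy--Schwarz gives $b^2\le a\int_0^ag(t(\sigma))^2\,\d\sigma$. Also, $\int_{t(\sigma)}^\infty ae^{-H}\d t=e^{-H(t(\sigma))}$. By Fubini's theorem,
\[
\int_{\{a>0\}}b^2e^{-H}\,\d t\le\int_0^{H(\kappa)}g(t(\sigma))^2e^{-H(t(\sigma))}\,\d\sigma .
\]
The set $\{a<0\}$ is symmetric and $b=0$ on $\{a=0\}$. Adding, we get \eqref{eq:hardy}.
\end{proof}

\subsection{The inequality}
Let $\T^n:=\R^n/\mathbb Z^n$.

\begin{proposition}\label{prop:vol}
There are $C,c>0$ and a function $\omega$ with $\omega(0^+)=0$, depending only on $V$, such that the following holds for small $\eta>0$. Let $A:\T^n\to\R^{n\times n}$ and $\rho:\T^n\to\R$ be measurable, with $|A-I|\le\eta$, $|\rho-1|\le\eta$ and $\int\rho=1$. Assume that for all $p,v\in\R^n$
\begin{align}
\int_{\T^n}\rho\,H\big(A(p+\nabla w)\big)&\ge H(p)-\eta^3(1+|p|)&&\text{if }\Lip(w)\le1,\tag{$H_1$}\label{H1}\\
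\int_{\T^n}F\big(A^{-T}(v+\beta)\big)&\ge F(v)-\eta^3(1+|v|)&&\text{if }|\beta|\le1,\ \dive\beta=0,\ \textstyle\int\beta=0.\tag{$H_\infty$}\label{Hi}
\end{align}
Then the volume excess $J:=\int_{\T^n}(\det A)^{-1}-1$ satisfies
\begin{align}
J&\le\omega(\eta)\eta^2,\label{eq:vol1}\\
J&\le\omega(\eta)\eta^2+C\|A-I\|_{L^2}^2-c\|\rho-1\|_{L^2}^2.\label{eq:vol2}
\end{align}
\end{proposition}

Condition \eqref{H1} says that oscillations cannot lower the $L^1$ energy below the flat one. Condition \eqref{Hi} is the dual form of the same statement for the $L^\infty$ energy.

\begin{proof}
We argue along an arbitrary sequence of data with $\eta\to0$. Put $M:=A-I$ and $r:=\rho-1$.

\noindent\textsc{Step 1: averaging.} Fix finitely many $\varphi_l,\chi_l\in C_c^\infty(\R^n)$. Let $w_l$ be $O(\eta)$-Lipschitz functions on $\T^n$, and let $\beta_l$ be divergence-free fields of mean zero and size $O(\eta)$. Set
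\begin{equation}\label{eq:YZ}
Y_x(p):=\sum_l\varphi_l(p)\nabla w_l(x),\qquad Z_x(v):=\sum_l\chi_l(v)\beta_l(x).
\end{equation}
Use \eqref{H1} with $\nabla w=Y_x(p)$, average in $p$, and apply \eqref{eq:taylor} to the field $Mp+Y_x+MY_x$. The terms of first order add up to $\int\tr M$, by \eqref{eq:ibp} and $\int Y_x\,\d x=0$. Since
\[
(\det A)^{-1}=1-\tr M+\tfrac12\big((\tr M)^2+\tr(M^2)\big)+O(\eta^3),
\]
we obtain
\begin{equation}\label{eq:JP}
J\le\int\cP(M,r,Y_x)\,\d x+O(\eta^3).
\end{equation}
Do the same with \eqref{Hi}, using $A^{-T}=I-M^T+O(|M|^2)$ and $\frac12D^2F(y+z,y+z)\le D^2F(y,y)+D^2F(z,z)$. This gives
\begin{equation}\label{eq:JQ}
-J\le\int\cQ(M,Z_x)\,\d x+C\eta^2+O(\eta^3).
\end{equation}
Here $C$ depends only on $V$, while the terms $O(\eta^3)$ depend on the test functions.

\noindent\textsc{Step 2: the zero frequency.} Let $\bar M:=\int M$ and let $M_0$ be a limit point of $\bar M/\eta$. Taking $w=0$ and $\beta=0$ at points of differentiability, we find $\nabla H(p)\cdot M_0p\ge0$ and $M_0\nabla F(v)\cdot v\le0$ almost everywhere. By \eqref{eq:ibp} both expressions have average $\tr M_0$, so both vanish. By \eqref{eq:P}, $\cP(\bar M,0,0)=o(\eta^2)$.

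\noindent\textsc{Step 3: the other frequencies.} Fix $s\in(0,\frac12)$, and let $\Pi_\kappa$ be the orthogonal projection on $\kappa^\perp$. If $|\kappa|=1$ and $|M'|^2+r'^2=1$, there are $\varphi$ and $Z$ with
\[
\cP(M',r',\varphi\kappa)+s\,\cQ(M',\Pi_\kappa Z)<s .
\]
Indeed, use Lemma \ref{lem:bal} and $Z=0$ if $(\kappa,M')$ is balanced, and Lemma \ref{lem:unbal} and $\varphi=0$ if it is not. The inequality is open in $(\kappa,M',r')$, so finitely many pairs $(\varphi^i,Z^i)$ suffice.

Expand $(M-\bar M,r)=\sum_k(M_k,r_k)e_k$ in the real orthonormal basis of sines and cosines, and let $\kappa_k$ be the direction of the frequency of $e_k$. Put $m_k:=(|M_k|^2+r_k^2)^{1/2}$, and when $m_k>0$ let $i(k)$ be an index suited to $(\kappa_k,M_k/m_k,r_k/m_k)$. Define
\[
Y_x:=\sum_km_k\,\varphi^{i(k)}\kappa_k\,e_k(x),\qquad Z_x:=\sum_km_k\,\Pi_{\kappa_k}Z^{i(k)}\,e_k(x).
\]
By Parseval's identity and Step 2,
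\begin{equation}\label{eq:pars}
\int\cP(M,r,Y_x)+s\,\cQ(M,Z_x)\,\d x\le2s\eta^2+o(\eta^2).
\end{equation}
These fields have the form \eqref{eq:YZ}, with $\varphi_l,\chi_l$ depending only on $s$. Moreover $\beta_l=\dive W_l$ for antisymmetric matrix fields $W_l$, and $\Gamma:=\sum_l(|\nabla w_l|+|\nabla W_l|)$ satisfies $\|\Gamma\|_{L^2}\le C_s\eta$.

\noindent\textsc{Step 4: truncation.} To use Step 1 we need bounds in $L^\infty$. For $\lambda\ge1$ let $O_\lambda$ be the set where the maximal function of $\Gamma$ exceeds $\lambda\eta$. By Lipschitz truncation \cite{AF} we can modify $w_l,W_l$ on $O_\lambda$, keeping $W_l$ antisymmetric, so that they become $C\lambda\eta$-Lipschitz.

The new integrand in \eqref{eq:pars} is at most $C_s\lambda^2\eta^2$. The old one is at least $-C_s\eta(\eta+\Gamma)$, because its part quadratic in $(Y,Z)$ is nonnegative. They agree a.e.\ outside $O_\lambda$, so the integral increases by at most $C_s\eta^2(\lambda^2|O_\lambda|+|O_\lambda|^{1/2})$. The maximal inequality gives $\int_1^\infty\lambda|O_\lambda|\,\d\lambda\le C_s$. Hence the increase is at most $s\eta^2$ for some $\lambda$ bounded in terms of $s$ only.

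Adding \eqref{eq:JP} to $s$ times \eqref{eq:JQ}, we get $(1-s)J\le(3+C)s\eta^2+o(\eta^2)$. As $s$ is arbitrary, \eqref{eq:vol1} follows.

For \eqref{eq:vol2}, let $\varphi_\kappa(p):=\chi(p)\,\kappa\cdot p$, with $\chi$ a cut-off so wide that $\langle\partial_\kappa\varphi_\kappa\rangle_H\ge\frac12$ for all $\kappa$. By \eqref{eq:P} and \eqref{eq:ibp}, for a small fixed $t>0$ we have $\cP(M',r',-tr'\varphi_\kappa\kappa)\le C|M'|^2-cr'^2$. Use this test function at each frequency, truncate as above and apply \eqref{eq:JP}.
\end{proof}

\subsection{A null Lagrangian which detects isometries}
For $P=(P_1,\dots,P_k)\in(\R^n)^k$, $k\ge n$, let $P'$ be the matrix with columns $P_1,\dots,P_n$.

\begin{lemma}\label{lem:null}
There are $k\ge n$, $c>0$, a tuple $\bar p\in(B^*)^k$ with $\bar p'$ invertible, and a linear combination $\Lambda$ of the $n\times n$ minors of $P$, such that $\Lambda(\bar p)=1$ and
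\begin{equation}\label{eq:null}
1-\Lambda(P)\ge c\,\dist\big(P'(\bar p')^{-1},G\big)^2\qquad\forall P\in(B^*)^k .
\end{equation}
\end{lemma}

\begin{proof}
\textsc{Step 1.} We claim that if $(v_i)$ is a sufficiently dense finite subset of $\{F=1\}$ and $p_i\in\partial F(v_i)$, then for matrices $B$ in any bounded set
\begin{equation}\label{eq:rig}
\dist(B,G)\le C\Big(|\det B-1|+\max_i\,(H(Bp_i)-1)^+\Big).
\end{equation}
Let $\mathfrak g$ be the Lie algebra of $G$. There is $c_0>0$ such that, for all sufficiently dense families,
\[
|\tr M|+\max_i\,(Mp_i\cdot v_i)^+\ge c_0|M|\qquad\forall M\perp\mathfrak g .
\]
Otherwise we would find in the limit a unit $M\perp\mathfrak g$ with $\tr M=0$ and $M\nabla F(v)\cdot v\le0$ almost everywhere. By \eqref{eq:ibp} equality holds a.e., so $e^{tM^T}$ preserves $F$ and $M\in\mathfrak g$, a contradiction.

Write $B=g(I+M)$ with $g$ a nearest point of $G$, so that $M\perp\mathfrak g$. Then $H(Bp_i)\ge1+Mp_i\cdot v_i$ and $\det B=1+\tr M+O(|M|^2)$. This gives \eqref{eq:rig} in a neighborhood of $G$ which does not depend on the family. As the families become dense, the convex hull of the $p_i$ tends to $B^*$, and a matrix of determinant $1$ mapping $B^*$ into itself is in $G$. So for dense families the right hand side of \eqref{eq:rig} has no zeros outside that neighborhood, and the claim follows.

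\noindent\textsc{Step 2.} Put $y(P):=\big(\det P',({\rm adj}(P')P_i)_{i>n}\big)$. By Cramer's rule its entries are minors of $P$, up to sign. For $z=(z_0,(z_i)_{i>n})$ let $\sigma(z):=\max\{z\cdot y(P):P\in(B^*)^k\}$. This function is convex, hence twice differentiable a.e.\ by Alexandrov's theorem. Pick such a point $z$ with $z_0\in[1,2]$, and with the $z_i$ nonzero, very small and with very dense directions. Let $\bar p$ be a maximizer.

For all $w$ we have $\sigma(z+w)\le\sigma(z)+w\cdot y(\bar p)+C|w|^2$. Since $(z+w)\cdot y(P)\le\sigma(z+w)$, the choice $w=(y(P)-y(\bar p))/2C$ yields
\[
\sigma(z)-z\cdot y(P)\ge c\,\epsilon^2,\qquad\epsilon:=|y(P)-y(\bar p)| .
\]
As the $z_i$ are small, $\det\bar p'$ is at least half the maximum of $\det$ on $(B^*)^n$, so $(\bar p')^{-1}$ is bounded in terms of $V$. Maximality in $P_i$, $i>n$, means that $\bar p_i\in\partial F((\bar p')^{-T}z_i)$. Thus Step 1 applies to $(\bar p_i)_{i>n}$.

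Let $B:=P'(\bar p')^{-1}$. If $\epsilon$ is small, then $\det B=1+O(\epsilon)$ and $P_i=B\bar p_i+O(\epsilon)$, so \eqref{eq:rig} gives $\dist(B,G)\le C\epsilon$. Otherwise this bound is trivial. We take $\Lambda:=z\cdot y/\sigma(z)$.
\end{proof}

\section{Rectifiability}

\subsection{Finding one rectifiable piece}

\begin{proposition}\label{prop:main}
Let $(\X_j,\sfd_j,\mm_j)$ be $\mcp(K_j,N)$ spaces with $K_j\to0$, let $E_j\subset\X_j$ be closed, $x_j\in E_j$ and $\delta_j\downarrow0$. Assume that for a normed space $V$:
\begin{itemize}
\item[{\rm i)}] $\DD\big((\X_j,\sfd_j/s,y),V\big)\le\delta_j$ for all $y\in E_j$ and $0<s\le1/\delta_j$;
\item[{\rm ii)}] $\mm_j(B_R(x_j)\setminus E_j)/\mm_j(B_1(x_j))\to0$ for every $R>0$.
\end{itemize}
Then for large $j$ the set $E_j$ contains a compact rectifiable set of positive measure.
\end{proposition}

\begin{proof}
Suppose that this fails along a subsequence. By i) and Lemma \ref{lem:plans}, after normalizing the measures, $\X_j$ converges to $(V,\Leb)$. Put $\Omega:=[0,1]^n$ and fix $R\ge8$ with $\Omega\subset B^V_{R/4}$.

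Let $\bar p,\Lambda$ be given by Lemma \ref{lem:null}. Choose $1$-Lipschitz functions $f^1,\dots,f^k$ on $\X_j$ converging to the linear functions $z\mapsto\bar p_i\cdot z$. Define $u:\X_j\to\R^n$ by $\bar p_i\cdot u=f^i$ for $i\le n$. The maps $u$ are equi-Lipschitz and converge to the identity.

We fix a small $\eta>0$, take $j$ large and mostly drop it from the notation. The constants $C,c>0$ depend only on $V$ and $N$. The symbol $o(\cdot)$ refers to $j\to\infty$ with $\eta$ fixed, and is uniform in all points, scales and cubes. Such uniform statements are obtained by contradiction from the following fact.

Call \emph{frame} at $(y,s)$ a Borel map $\iota:B_s(y)\to V$ which changes distances by at most $10\delta_js$. By i), frames exist for $y\in E_j$ and $s\le1$. For any $y_j\in E_j$ and $s_j\le1$, a subsequence of $(\X_j,\sfd_j/s_j,y_j)$ converges to $V$, and the normalized measures converge to $\Leb$ by Lemma \ref{lem:plans}. Up to translations, rescaled frames subconverge to isometric embeddings of $B^V_1$ in $V$. These are affine, by invariance of domain and Mankiewicz's theorem \cite{Ma}. As frames can be composed with isometries of $V$, every affine isometry is such a limit.

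\medskip
\noindent\textsc{Step 1: stopping time.} For $y\in E_j\cap\bar B_{2R}(x_j)$ and dyadic $s\le1$, call $(y,s)$ \emph{good} if
\[
\fint_{B_s(y)}|u-\iota|\,\d\mm\le\eta s\ \text{ for some frame }\iota,\qquad\text{and}\qquad\Big|\frac{\mm(B_s(y))}{\Leb(B^V_s)}-1\Big|\le\eta .
\]
Put $\eps:=C\eta^{1/(n+1)}$. Since $u$ is Lipschitz, at a good pair it is uniformly $\eps s$-close to the frame. So $u$ changes distances in $B_s(y)$ by at most $C\eps s$, and $u(B_s(y))$ is $C\eps s$-dense in $u(y)+B^V_s$.

Let $s(y)$ be the largest dyadic $s\le1$ such that $(y,s)$ is not good, and $s(y):=0$ if there is none. By the convergence of $u$ and $\mm$, $\sup_ys(y)=o(1)$.

Let $T_l$ be the closure of $\{y:s(y)<2^{-l}\}$ and $T:=\bigcap_lT_l$. On $T$ the map $u$ is locally bi-Lipschitz and $\mm(B_s(y))\le Cs^n$ for small $s$. Thus $T$ is rectifiable, and so $\mm(T)=0$. Removing $T_l$, for $l$ large, we get $S\subset E_j\cap\bar B_{2R}(x_j)$ with $\mm(B_{2R}(x_j)\setminus S)=o(1)$ and $\inf_Ss>0$. Define
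\[
\tau(x):=\max\Big\{\tfrac1{100}\sfd(x,S),\ \sup_{y\in S}\big(s(y)-\tfrac1{100}\sfd(x,y)\big)\Big\}.
\]
This function is $\frac1{100}$-Lipschitz, $\inf\tau>0$, and $\tau=o(1)$ on $W:=\bar B_R(x_j)$. For $x\in W$ pick $y\in S$ with $\sfd(x,y)\le101\tau(x)$. Then $s(y)\le\tau(y)\le3\tau(x)$, hence:
\begin{equation}\label{eq:good}
\text{if }\tau(x)\le t\le\tfrac1{600},\text{ there is a good pair }(y,s)\text{ with }\sfd(x,y)\le101t\text{ and }300t\le s\le600t .
\end{equation}

\medskip
\noindent\textsc{Step 2: local models.} We smooth $u$ at scale $\tau$:
\begin{equation}\label{eq:psi}
\psi(x):=\frac{\int u(x')\,(\tau(x)-\sfd(x,x'))^+\,\d\mm(x')}{\int(\tau(x)-\sfd(x,x'))^+\,\d\mm(x')} .
\end{equation}
By doubling, $\psi$ is $C$-Lipschitz on $W$, and it converges to the identity. Preimages under $\psi$ are taken in $W$.

Let $x\in W$ and $t:=\tau(x)$. By \eqref{eq:good} and compactness, there are a Borel map $\iota_x:B_{100t}(x)\to B^V_{100t}$ with $\iota_x(x)=0$ and a number $c_x$ with $|c_x-1|\le\eta$ such that:
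\begin{itemize}
\item[$\circ$] $\iota_x$ changes distances by $o(t)$ and has $o(t)$-dense image;
\item[$\circ$] after rescaling to unit size, $(\iota_x)_\sharp\mm$ is weakly $o(1)$-close to $c_x\Leb$;
\item[$\circ$] $u-\iota_x$ is within $C\eta t$ of a constant in mean, and within $C\eps t$ uniformly.
\end{itemize}
For a $1$-Lipschitz function $f$ put $f_x(z):=\inf_{x'}\{f(x')+F(z-\iota_x(x'))\}$. It is $1$-Lipschitz on $V$ and $f=f_x\circ\iota_x+o(t)$. In this way we get $f^i_x$, the corresponding map $u_x$, and a $\frac1{100}$-Lipschitz function $\tau_x$.

Let $\psi_x:B^V_{40t}\to\R^n$ be given by formula \eqref{eq:psi} in $(V,\Leb)$, with data $u_x,\tau_x$. Then $\psi=\psi_x\circ\iota_x+o(t)$. In $V$ the kernel is Lipschitz and symmetric, so it reproduces affine maps. Hence for every affine map $L$
\begin{equation}\label{eq:Dpsi}
\|D\psi_x-DL\|_{L^\infty(B^V_{at})}\le\frac Ct\fint_{B^V_{2at}}|u_x-L|\,\d\Leb,\qquad3\le a\le40 .
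\end{equation}
In particular $|D\psi_x-I|\le C\eta$. So $\psi_x$ is bi-Lipschitz, and $\psi_x(B^V_{at})$ contains $\psi_x(0)+B^V_{(1-C\eta)at}$. For the same reason $|\psi-u|\le C\eps\tau$ on $W$.

\medskip
\noindent\textsc{Step 3: a Finsler metric on $\Omega$.} We first check that $\psi$ is almost a bijection, in the sense that
\begin{gather}
\sfd(x,x')\le2F(\psi(x)-\psi(x'))+o(\tau(x))\qquad\forall x,x'\in W,\label{eq:inj}\\
\forall z\in\Omega\quad\exists x\in W:\quad F(z-\psi(x))\le\tau(x)/2 .\label{eq:surj}
\end{gather}
For \eqref{eq:inj}, use $\psi_x$ if $\sfd(x,x')\le30\tau(x)$, and the convergence of $\psi$ if $\sfd(x,x')\ge\frac1{600}$. In between, use \eqref{eq:good} with $t=\sfd(x,x')$ together with $|\psi-u|\le C\eps\tau$.

For \eqref{eq:surj}, let $x\in W$ minimize $t:=F(z-\psi(x))$. Then $t=o(1)$ and $x\in B_{R/2}(x_j)$. If $t>\tau(x)/2$, then \eqref{eq:good} at scale $2t$ gives $x'\in B_{Ct}(x)$ with $F(z-u(x'))\le C\eps t$. Hence $F(z-\psi(x'))\le C\eps t<t$, a contradiction.

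Consider the maximal dyadic cubes $Q\subset\Omega$ contained in $\psi(x)+B^V_{\tau(x)}$ for some $x=x_Q\in W$. We use the subscript $Q$ in place of $x_Q$ and put $t_Q:=\tau(x_Q)$. By \eqref{eq:surj} these cubes form a finite partition of $\Omega$. By maximality, \eqref{eq:inj} and \eqref{eq:surj}, the side of $Q$ is comparable to $t_Q$. Moreover $\psi^{-1}(Q)\subset B_{3t_Q}(x_Q)$ and $Q\subset\psi_Q(B^V_{3t_Q})$. On $Q$ we define
\[
A:=(D\psi_Q)^T\circ\psi_Q^{-1},\qquad\rho:=c_Q/\det A .
\]
Then $|A-I|+|\rho-1|\le C\eta$. On $Q$ we have $\rho\Leb=(\psi_Q)_\sharp(c_Q\Leb)$, which after rescaling is weakly $o(1)$-close to $\psi_\sharp\mm$. In particular $\int_\Omega\rho=1+o(1)$.

To glue functions we use cut-offs $\zeta_Q$, supported in $Q$, equal to $1$ outside a boundary layer of width $\sigma_jt_Q$, and $C/(\sigma_jt_Q)$-Lipschitz. We let $\sigma_j\to0$ so slowly that the errors $o(t_Q)$ multiplied by $\zeta_Q$ below are $o(\sigma_jt_Q)$. The layers have total measure $o(1)$ for both $\Leb$ and $\psi_\sharp\mm$.

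\medskip
\noindent\textsc{Step 4: condition \eqref{Hi}.} We claim that for each $1$-Lipschitz function $f$ on $\X_j$ there is a $C$-Lipschitz function $U$ on $\Omega$ with
\begin{equation}\label{eq:transfer}
U\circ\psi=f+o(\tau)\ \text{ on }\psi^{-1}(\Omega),\qquad H(A\nabla U)\le1\ \text{ a.e.\ outside the layers}.
\end{equation}
Let $U_0(z):=\inf_{x\in W}\{f(x)+2F(z-\psi(x))\}$. By \eqref{eq:inj}, $U_0\circ\psi=f+o(\tau)$. Hence $U_0=f_Q\circ\psi_Q^{-1}+o(t_Q)$ on $Q$, and we can take
\[
U:=U_0+\sum_Q\zeta_Q\,(f_Q\circ\psi_Q^{-1}-U_0).
\]

Now let $v,\beta$ be as in \eqref{Hi}, with $\T^n$ identified with $\Omega$. Take $q\in B^*$ with $q\cdot v=F(v)$, and $f$ converging to $z\mapsto q\cdot z$. Then $U-q\cdot z=o(1)$ uniformly. Since $v+\beta$ is divergence-free, a cut-off near $\partial\Omega$ gives $\int_\Omega(\nabla U-q)\cdot(v+\beta)=o(1)(1+|v|)$. Therefore
\begin{equation}\label{eq:Hi}
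\int_\Omega F\big(A^{-T}(v+\beta)\big)\ge\int_\Omega\nabla U\cdot(v+\beta)-o(1)(1+|v|)\ge F(v)-o(1)(1+|v|).
\end{equation}

\medskip
\noindent\textsc{Step 5: condition \eqref{H1}.} We claim that, uniformly over $1$-Lipschitz functions $\Phi$ on $\R^n$,
\begin{equation}\label{eq:H1}
\int_\Omega\rho\,H(A\nabla\Phi)\ge H\Big(\int_\Omega\nabla\Phi\Big)-o(1).
\end{equation}
There are $C$-Lipschitz functions $g_Q$ on $B_{10t_Q}(x_Q)$ with $g_Q=\Phi\circ\psi+o(t_Q)$ and
\[
\int_{\psi^{-1}(Q)}\lip g_Q\,\d\mm\le c_Q\int_{\psi_Q^{-1}(Q)}H\big(\nabla(\Phi\circ\psi_Q)\big)+o(t_Q^n)=\int_Q\rho\,H(A\nabla\Phi)+o(t_Q^n).
\]
Indeed, along any sequence of cubes we can rescale and assume that $Q$, $\psi_Q$ and $\Phi\circ\psi_Q$ converge up to translations. We then apply Lemma \ref{lem:lift} to the limit function, and use the lower semicontinuity of $g\mapsto\int H(\nabla g)$.

Put $g:=\Phi\circ\psi+\sum_Q(\zeta_Q\circ\psi)(g_Q-\Phi\circ\psi)$. This function is locally $C$-Lipschitz and uniformly $o(1)$-close to $\Phi\circ\psi$, and
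\[
\int_{\psi^{-1}(\Omega)}\lip g\,\d\mm\le\int_\Omega\rho\,H(A\nabla\Phi)+o(1).
\]
Let $v$ be an exposed point of $\{F\le1\}$, let $\pi_j$ be given by Lemma \ref{lem:plans} with radius $R/2$, and let $\theta\in C_c^\infty({\rm int}\,\Omega;[0,1])$. The bounds on speed and compression give
\[
\iint_0^1\theta(\psi(\gamma_t))\,(g\circ\gamma)'_t\,\d t\,\d\pi_j(\gamma)\le(1+o(1))\int_{\psi^{-1}(\Omega)}\lip g\,\d\mm .
\]
The expression $\int_0^1h_1h_2'$ is continuous under uniform convergence of equi-Lipschitz functions. So the left hand side equals, up to $o(1)$,
\[
\int_{B^V_{R/2}}\int_0^1\theta(z+tv)\,\nabla\Phi(z+tv)\cdot v\,\d t\,\d z=\int_\Omega\theta\,\nabla\Phi\cdot v .
\]
We can take $\theta$ arbitrarily close to $1$ in $L^1(\Omega)$, and $H$ is approximated locally uniformly by maxima over finitely many exposed points. This proves \eqref{eq:H1}.

Apply \eqref{eq:H1} to $\Phi=(p\cdot z+w)/(1+|p|)$. Together with \eqref{eq:Hi}, this shows that for large $j$ Proposition \ref{prop:vol} applies to $A$ and $\rho/\int\rho$, with $C\eta$ in place of $\eta$. From now on $\omega$ denotes any quantity depending only on $\eta,V,N$ which tends to $0$ with $\eta$. Thus $J\le\omega\eta^2$.

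\medskip
\noindent\textsc{Step 6: the distortion is much smaller than $\eta$.} Let $U=(U^1,\dots,U^k)$ correspond to $(f^1,\dots,f^k)$ as in \eqref{eq:transfer}, and set
\[
\cE:=\frac1{\det A}-\Lambda(\nabla U)=\frac{1-\Lambda(A\nabla U)}{\det A}.
\]
This function is bounded, and by \eqref{eq:null} it is nonnegative outside the layers. By the weak continuity of minors, $\int_\Omega\Lambda(\nabla U)\to\Lambda(\bar p)=1$. Hence
\begin{equation}\label{eq:E}
\int_\Omega|\cE|=J+o(1)\le\omega\eta^2,\qquad J\ge-o(1).
\end{equation}

Let $x\in W$ and $t=\tau(x)$ be such that $D_x:=\psi_x(B^V_{10t})\subset\Omega$. By \eqref{eq:inj}, the cubes meeting $D_x$ have $x_Q\in B_{30t}(x)$. So they have size comparable to $t$, and $c_Q=c_x+o(1)$. Thus, up to errors $o(t^n)$,
\[
c_x\int_{D_x}\frac1{\det A}=\int_{D_x}\rho=\mm(\psi^{-1}(D_x))=c_x\Leb(B^V_{10t}).
\]
Also, $U^i\circ\psi_x=f^i_x+o(t)$. A change of variables and the weak continuity of minors then give
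\[
\int_{D_x}\cE=\int_{B^V_{10t}}\big(1-\Lambda(\nabla f^1_x,\dots,\nabla f^k_x)\big)+o(t^n)\ge c\int_{B^V_{10t}}\dist(Du_x,G)^2-o(t^n).
\]
In the last step we used \eqref{eq:null}, the identities $(Du_x)^T\bar p_i=\nabla f^i_x$ for $i\le n$, and $G^T=G$.

By the rigidity estimate of Friesecke--James--M\"uller \cite[Theorem 3.1]{FJM}, the $L^2$ distance of $Du_x$ from a suitable constant rotation is at most $C\|\dist(Du_x,SO(n))\|_{L^2}$. Since $G\subset SO(n)$, its distance from a suitable constant element of $G$ is at most $C\|\dist(Du_x,G)\|_{L^2}$. (For $n=1$ this is trivial.) Put
\[
\alpha(x)^2:=\inf\Big\{t^{-2}\fint_{B^V_{10t}}|u_x-L|^2\ :\ L\text{ affine},\ DL\in G\Big\}.
\]
By the Poincar\'e inequality,
\begin{equation}\label{eq:alpha}
t^n\alpha(x)^2\le C\int_{D_x}|\cE|+o(t^n).
\end{equation}

The sets $D_{x_Q}$ have bounded overlap, and the cubes with $D_{x_Q}\not\subset\Omega$ have total measure $o(1)$. By \eqref{eq:Dpsi} with $a=3$, $\dist(A,G)\le C\alpha(x_Q)$ on $Q$. So \eqref{eq:E} and \eqref{eq:alpha} give $\int_\Omega\dist(A,G)^2\le\omega\eta^2$.

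Multiplying $A$ on the left by a measurable $G$-valued map affects neither \eqref{H1}, \eqref{Hi} nor $\det A$. We may thus assume that $|A-I|=\dist(A,G)$. Then \eqref{eq:vol2} and $J\ge-o(1)$ give $\|\rho-1\|_{L^2}^2\le\omega\eta^2$. Since $c_Q=\rho\det A$ on $Q$,
\begin{equation}\label{eq:c}
\sum_Qt_Q^n\,|c_Q-1|^2\le\omega\eta^2 .
\end{equation}

\medskip
\noindent\textsc{Step 7: contradiction.} Call $y\in S$ \emph{dominant} if $\tau(y)\le2s(y)$. For such a point
\begin{equation}\label{eq:stop}
\alpha(y)+|c_y-1|\ge c\eta .
\end{equation}
Indeed, $s(y)\in[\tau(y)/2,\tau(y)]$, and every affine isometry is a limit of frames. So if \eqref{eq:stop} failed, the pair $(y,s(y))$ would be good for large $j$.

If $y\in S$ is not dominant, there is $y'\in S$ with $s(y')>2s(y)+\frac1{100}\sfd(y,y')$. Iterating, we reach a dominant $y_*$ with $\sfd(y,y_*)<200s(y_*)$. By Vitali's covering lemma there are dominant points $y_a$ such that the balls $B_{200s(y_a)}(y_a)$ are disjoint and meet $S\cap\psi^{-1}([\frac13,\frac23]^n)$, while their fivefold enlargements cover this set.

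The set has measure at least $c$, so by doubling $c\le\sum_a\tau(y_a)^n\le C$. The sets $D_{y_a}$ lie in $\Omega$, and they have bounded overlap by \eqref{eq:inj}. From \eqref{eq:E}--\eqref{eq:stop} we conclude that
\[
c\eta^2\le\sum_a\tau(y_a)^n\big(\alpha(y_a)^2+|c_{y_a}-1|^2\big)\le\omega\eta^2+o(1).
\]
This is absurd if $\eta$ is small and $j$ is large.
\end{proof}

\subsection{MCP spaces}

\begin{theorem}\label{thm:mcp}
For every $N\in(1,\infty)$ there is $\delta>0$ with the following property. Let $(\X,\sfd,\mm)$ be an $\mcp(K,N)$ space, $K\in\R$. Then the set of points $x$ for which there is a finite-dimensional normed space $V_x$ with
\[
\DD(\Y,V_x)\le\delta\qquad\forall\,\Y\in\Tan(\X,x)
\]
is rectifiable.
\end{theorem}

\begin{proof}
The set in question is covered by the closed sets
\[
E(V,s_0):=\{x:\DD((\X,\sfd/s,x),V)\le2\delta\ \ \forall s\le s_0\},
\]
where $s_0>0$ is rational and $V$ runs through a countable dense family of normed spaces. We show that for small $\delta=\delta(N)$ all these sets are rectifiable.

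Otherwise there are counterexamples $\X_j,V_j$ with $\delta\to0$. By exhaustion, each of them contains a compact set $E_j$ of positive measure with no rectifiable subset of positive measure. Rescale around a density point $x_j$ of $E_j$. If the scaling factors are large enough, then $K_j\to0$, $s_0\to\infty$, and ii) of Proposition \ref{prop:main} holds.

By doubling, $\dim V_j$ is bounded in terms of $N$. It is positive for large $j$, because tangent cones contain rays. Hence a subsequence of $(V_j)$ converges to a normed space $V$, and i) holds as well. This contradicts Proposition \ref{prop:main}.
\end{proof}

\subsection{CD spaces}\label{sec:cd}

\begin{theorem}\label{thm:cd}
For every $N\in(1,\infty)$ there is $\delta'>0$ such that in any $\cd(K,N)$ space, $K\in\R$, the set
\[
\{x\in\X:\diam\Tan(\X,x)\le\delta'\}
\]
is rectifiable.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:known} i) we only need to consider points at which $\Tan(\X,x)$ is closed under change of base point. We claim that, if $\delta'$ is small, such points of our set satisfy the assumption of Theorem \ref{thm:mcp}.

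If not, take counterexamples $(\X_j,x_j)$ with $\diam\Tan(\X_j,x_j)\to0$, and $\Y_j\in\Tan(\X_j,x_j)$. Equip $\Y_j$ with a normalized limit measure. A subsequence converges to an unbounded $\cd(0,N)$ space $(\Y,\sfd,\nu)$.

For $y\in\Y$ and $s>0$, the space $(\Y,\sfd/s,y)$ is a limit of elements of $\Tan(\X_j,x_j)$. So the pointed unit balls of all these spaces are isometric. By the Ascoli--Arzel\`a theorem the pointed spaces themselves are isometric.

By Theorem \ref{thm:known} ii), $\Y$ is a sub-Finsler Carnot group. By Lemma \ref{lem:plans}, $\nu$ is a Haar measure. By Theorem \ref{thm:known} iii), $\Y$ is a normed space. Then for large $j$ all elements of $\Tan(\X_j,x_j)$ are $\delta$-close to $\Y$, a contradiction.
\end{proof}

\begin{corollary}\label{cor}
For a $\cd(K,N)$ space $(\X,\sfd,\mm)$ the following are equivalent:
\begin{itemize}
\item[{\rm i)}] $\X$ is rectifiable;
\item[{\rm ii)}] $\Tan(\X,x)$ has a single element for $\mm$-a.e.\ $x$;
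\item[{\rm iii)}] $\diam\Tan(\X,x)\le\delta'(N)$ for $\mm$-a.e.\ $x$.
\end{itemize}
In this case, for $\mm$-a.e.\ $x$ the tangent cone is a normed space of some dimension $n(x)$, and $\lim_{r\downarrow0}r^{-n(x)}\mm(B_r(x))$ exists in $(0,\infty)$.
\end{corollary}

\begin{proof}
ii) $\Rightarrow$ iii) is trivial, and iii) $\Rightarrow$ i) is Theorem \ref{thm:cd}. Assume i), with pieces $E_i$. By Kirchheim's results \cite{Ki}, at $\mathcal H^{n_i}$-a.e.\ point $E_i$ has a unique tangent cone, which is an $n_i$-dimensional normed space, and $\mathcal H^{n_i}|_{E_i}$ has density one. As $\mm$ is locally doubling, $\X$ and $E_i$ have the same tangent cones at the $\mm$-density points of $E_i$. This gives ii), and the last claim follows from Lebesgue's differentiation theorem.
\end{proof}

\begin{remark}\rm
The Heisenberg group shows that Theorem \ref{thm:cd} fails for $\mcp(K,N)$ spaces. In Theorem \ref{thm:mcp} the dimension of $V_x$ need not be a.e.\ constant, by the examples of \cite{KR}. Our argument compares all small scales at a point with one norm. It does not cover the case in which all tangent cones are normed spaces, but far from each other.\fr
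\end{remark}

\end{document}
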